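\documentclass[11pt]{amsart}

\usepackage[left=1in, right=1in, top=1.2in, bottom=1.2in]{geometry}
\usepackage{amssymb, mathtools, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Maximal abelian extensions in positive characteristic]{The maximal abelian extension of a function field of positive characteristic is not large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
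A field is large if every smooth curve over it with a rational point has infinitely many. It is a well-known open problem whether the maximal abelian extension of $\mathbb{Q}$ is large, and it is also unknown whether Hilbert's tenth problem is solvable over this field. We answer the corresponding questions for global function fields. For every function field $K$ of characteristic $p>0$ we exhibit a smooth affine plane curve with exactly one point over the maximal abelian extension $K^{\ab}$, and so $K^{\ab}$ is not large. We also show that $K$ is defined inside $K^{\ab}$ by the solvability of finitely many Artin-Schreier equations. It follows that Hilbert's tenth problem is unsolvable over the maximal abelian extension of $\mathbb{F}_q(t)$, and over that of every infinite finitely generated field of positive characteristic.
\end{abstract}

\subjclass[2020]{Primary: 12E30; Secondary: 11R58, 11U05, 14G05}

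\keywords{Large fields, ample fields, maximal abelian extension, Artin-Schreier extensions, Hilbert's tenth problem}

\maketitle

\section{Introduction}

A central result of field arithmetic is Pop's theorem \cite{Pop1} that every finite split embedding problem over a \emph{large} field has a proper regular solution. Here a field $L$ is large (or \emph{ample}) if every smooth curve over $L$ that has an $L$-point has infinitely many. Separably closed fields, pseudo-algebraically closed fields, and fields with a non-trivial Henselian valuation are all large, while global fields are not. The notion has since become important in Galois theory, in the study of rational points, and in model theory; we refer to \cite{BF, Jarden, Pop2} for surveys.

For an infinite algebraic extension of a global field it is usually difficult to decide whether it is large. The best-known case is that of the maximal abelian extension $\mathbb{Q}^{\ab}$. If this field is large then Pop's theorem gives Shafarevich's conjecture that its absolute Galois group is free, and a theorem of Fehm and Petersen \cite{FP} gives that every nonzero abelian variety over it has infinite rank. For a global field $K$, it follows from the work of Frey and Prestel that $K^{\ab}$ is not pseudo-algebraically closed (see \cite[\S 11.5]{FJ}). That argument is local, however, and since Henselian fields are large it says nothing about curves that already have a smooth point. Infinite extensions that are not large have been constructed by controlling the growth of rational points in towers (see \cite[Chapter 6]{Jarden} and the work of Mazur and Rubin \cite{MR}), but these constructions do not reach $K^{\ab}$. To our knowledge there has been no global field $K$ for which it was known whether $K^{\ab}$ is large.

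A closely related problem is whether one can decide which polynomial equations have solutions in $K^{\ab}$. For $K=\mathbb{Q}$ even the decidability of the full first-order theory is open (see the survey \cite{Koe}). The two problems are linked by a theorem of Fehm \cite{Fehm1}, which shows that a perfect large field has no infinite proper Diophantine subfield. In positive characteristic, Hilbert's tenth problem is unsolvable over $\mathbb{F}_q(t)$ by results of Pheidas \cite{Ph} and Videla \cite{Vi}, and first-order undecidability has been proved for many infinite algebraic extensions of $\mathbb{F}_q(t)$ by Mart\'inez-Ranero, Salcedo and Utreras \cite{MSU} and by Shlapentokh and Springer \cite{SS}. The extensions they treat satisfy boundedness conditions on local degrees, which fail for the maximal abelian extension.

We settle both problems in positive characteristic. By a \emph{function field} we mean a finitely generated transcendental extension of some field.

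\begin{theorem}\label{thm:main}
Let $K$ be a function field of characteristic $p>0$ and let $K^{\ab}$ be its maximal abelian extension. Then there are $t\in K$ and integers $N,n\ge 0$ for which the following hold:
\begin{enumerate}
\item[(a)] the origin is the only $K^{\ab}$-point of the smooth affine curve
\begin{equation}\label{eq:curve}
x=y^{p^2}+t\,x^{p^3}+t^2\,(t^Nx)^{p^4},
\end{equation}
and in particular $K^{\ab}$ is not large;
\item[(b)] an element $x\in K^{\ab}$ lies in $K$ if and only if each of the equations
$$Y^p-Y=t^jx,\qquad 0\le j\le n,$$
has a solution in $K^{\ab}$, and in particular $K$ is Diophantine in $K^{\ab}$.
\end{enumerate}
If $K=k_0(t)$ is a rational function field then one can take $t$ to be the variable and $N=0$.
\end{theorem}

\begin{corollary}\label{cor:H10}
Let $K$ be an infinite finitely generated field of positive characteristic. Then there is no algorithm that decides whether a system of polynomial equations with coefficients in $K$ has a solution in $K^{\ab}$.
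\end{corollary}

We prove part (a) for a bigger field, which contains both $K^{\ab}$ and the maximal $p$-extension of $K$ (see Theorem \ref{thm:main2}). We point out that the imperfection of $K$ is used in an essential way. Over the perfect closure of $K$ the curve \eqref{eq:curve} is rational, and we make no claim about the perfect closure of $K^{\ab}$, about smooth projective curves, or about $\mathbb{Q}^{\ab}$.

The curve \eqref{eq:curve} is a form of the additive group of the kind classified by Russell \cite{Ru}. Rosenlicht \cite{Ro} observed that such a form can have finitely many points over a function field, and general finiteness theorems were proved by Oesterl\'e \cite{Oe}, Voloch \cite{Vo} and Jeong \cite{Je}. From this line of work we take the idea of differentiating the equation in order to bound the poles of a solution. Over an infinite extension this is not enough, since a solution may still have poles of small fractional order at arbitrarily many ramified places. Our main observation is that if a solution is an eigenvector for the Galois group, then each such pole forces a zero of one of its Frobenius twists, and on average the zeros outweigh the poles. For part (b) we combine this with a symmetry of the Artin-Schreier pairing that comes from the commutativity of the Galois group.

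The paper is organized as follows. In \S\ref{sec:prelim} we collect the facts we need about Hilbert's tenth problem, derivations, and Artin-Schreier extensions. In \S\ref{sec:eigen} we introduce eigenvectors and their components and prove the inequality between zeros and poles. We prove part (a) of Theorem \ref{thm:main} in \S\ref{sec:a}, and part (b) and Corollary \ref{cor:H10} in \S\ref{sec:b}.

\section{Preliminaries}\label{sec:prelim}

This section contains the background from logic and from the theory of function fields that is used later on.

\subsection{Diophantine sets}
A subset $X$ of a field $L$ is \emph{Diophantine} if there is a finite system of polynomial equations over $L$ in variables $x,y_1,\ldots,y_r$ such that $X$ is the set of $x\in L$ for which the system has a solution $(y_1,\ldots,y_r)\in L^r$. Undecidability passes from a Diophantine subfield to the ambient field, and we apply this to the following result, which is needed only for Corollary \ref{cor:H10}.

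\begin{theorem}\label{thm:ES}
Let $K$ be an infinite finitely generated field of positive characteristic. Then there is no algorithm that decides whether a system of polynomial equations with coefficients in $K$ has a solution in $K$.
\end{theorem}

\begin{proof}
See Pheidas \cite{Ph} and Videla \cite{Vi} for $K=\mathbb{F}_q(t)$, and Eisentr\"ager and Shlapentokh \cite{ES} for the general case.
\end{proof}

\subsection{Function fields}
Most of our work takes place over an algebraically closed field of constants.

\begin{notation}\label{not}
The following notation is in force for the rest of the paper:
\begin{enumerate}[(1)]
\item $K$ is a function field of characteristic $p>0$, and $k_0$ is a subfield over which $K$ is finitely generated of transcendence degree one;
\item $k$ is the algebraic closure of $k_0$ in a fixed algebraic closure of $K$, and $F=Kk$, so that $F$ is the function field of a smooth projective curve over $k$, whose genus we denote by $g$;
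\item $t$ is an element of $K$ that is not a $p$-th power in $F$;
\item $F^{\sep}$ is the separable closure of $F$ and $G=\Gal(F^{\sep}/F)$;
\item for each place $P$ of $F/k$, we let $v_P$ be the valuation with $v_P(F^*)=\mathbb{Z}$, and we fix an extension of it to $F^{\sep}$, again denoted by $v_P$;
\item $S$ is the finite set of places at which $t$ has a zero or a pole or at which $F/k(t)$ is ramified, and $Q\in S$ is a fixed pole of $t$.
\end{enumerate}
\end{notation}

An element $t$ as in (3) exists, since otherwise $F=Kk$ would be perfect. Any such $t$ is transcendental over $k$ and makes $F/k(t)$ finite and separable. When $K=k_0(t)$ we take $t$ to be the variable.

We call $f\in F^{\sep}$ a \emph{radical} if $f^m\in F$ for some positive integer $m$ prime to $p$. Applying the product formula to $f^m$ gives
\begin{equation}\label{eq:product}
\sum_P v_P(f)=0\qquad\text{for every nonzero radical } f.
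\end{equation}

Since $F^{\sep}$ is separable over $k(t)$, there is a unique $k$-algebra homomorphism
$$\theta\colon F^{\sep}\to F^{\sep}[\varepsilon]/(\varepsilon^3),\qquad \theta(f)=f+(D_1f)\varepsilon+(D_2f)\varepsilon^2,$$
with $\theta(t)=t+\varepsilon$. The maps $D_1$ and $D_2$ are the first two Hasse derivatives with respect to $t$. They preserve $F$, and $D_1=d/dt$ is a derivation, so it kills $p$-th powers. As $p^2\ge 3$, the map $\theta$ fixes every $p^2$-th power. Hence
\begin{equation}\label{eq:Hasse}
f=\alpha^{p^2}+t\beta^{p^2}+t^2\gamma^{p^2}\quad\Longrightarrow\quad \gamma^{p^2}=D_2f\quad\text{and}\quad \beta^{p^2}=D_1f-2tD_2f.
\end{equation}
We need a bound for these derivatives that is uniform over all radicals.

\begin{lemma}\label{lem:der}
For each place $P$ there is an integer $d_P\ge 1$ such that
$$v_P(D_jf)\ge v_P(f)-jd_P$$
for $j=1,2$ and all radicals $f$. If $t$ is regular at $P$ and $F/k(t)$ is unramified at $P$ then we may, and always will, take $d_P=1$. If $F=k(t)$ then $v_Q(D_jf)\ge v_Q(f)+j$ for $j=1,2$ and all radicals $f$.
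\end{lemma}

\begin{proof}
For $d\in\mathbb{Z}$, let $A_d$ be the ring of all $c_0+c_1\varepsilon+c_2\varepsilon^2\in F[\varepsilon]/(\varepsilon^3)$ with $v_P(c_j)\ge -jd$ for $j=0,1,2$. Such an element is a unit of $A_d$ if $v_P(c_0)=0$, and those with $c_0=1$ form a group $H_d$. It suffices to find $d$ such that $\theta(f)/f\in H_d$ for all nonzero radicals $f$. The map $f\mapsto\theta(f)/f$ is a homomorphism into a group of exponent dividing $p^2$, and so if $p\nmid m$ then $\theta(f)/f$ is a power of $\theta(f^m)/f^m$. Thus we need only consider a set of generators of $F^*$.

The valuation ring $\mathcal{O}_P\subseteq F$ is a localization of a finitely generated $k$-algebra. For large $d$ the images of the generators of this algebra lie in $A_d$, and then $\theta(\mathcal{O}_P)\subseteq A_d$. This gives $\theta(f)/f\in H_d$ for all $f\in\mathcal{O}_P^*$, and after increasing $d$ the same holds for one uniformizer. This proves the first assertion. In the situation of the second, $\mathcal{O}_P$ is a localization of an \'etale $k[t]$-algebra, so $\theta(\mathcal{O}_P)\subseteq A_0$, and the uniformizer $z=t-t(P)$ has $\theta(z)/z=1+\varepsilon/z\in H_1$. Finally, $k(t)^*$ is generated by $k^*$ and the elements $t-c$ with $c\in k$, and at $Q$ we have $1+\varepsilon/(t-c)\in H_{-1}$.
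\end{proof}

\subsection{Artin-Schreier extensions}\label{sec:AS}
We write $\wp(y)=y^p-y$ and $H=F/\wp(F)$, and we let $[f]$ denote the class of $f\in F$ in $H$. For $f\in F$ and $\sigma\in G$ we put
$$\langle f,\sigma\rangle=\sigma(y)-y\in\Fp,\qquad\text{where }\wp(y)=f.$$
By Artin-Schreier theory, this pairing identifies $H$ with the group of continuous homomorphisms from $G$ to $\Fp$.

Let $P$ be a place, fix a uniformizer $z$ at $P$, and let $\kappa_e(f)\in k$ be the coefficient of $z^{-e}$ in the Laurent expansion of $f\in F$. For each positive integer $e$ prime to $p$ we define
\begin{equation}\label{eq:lambda}
\lambda_{P,e}(f)=\sum_{i\ge 0}\kappa_{ep^i}(f)^{1/p^i}.
\end{equation}

\begin{remark}\label{rem:unram}
Each $\lambda_{P,e}$ induces an $\Fp$-linear map $H\to k$, and the intersection of the kernels of all of these maps has dimension at most $g$ over $\Fp$.
\end{remark}

\begin{proof}
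The map $\lambda_{P,e}$ is additive and satisfies $\lambda_{P,e}(f^p)=\lambda_{P,e}(f)$, which gives the first claim. Since $k[[z]]\subseteq\wp(k((z)))$, the element $f$ is congruent to $\sum_e\lambda_{P,e}(f)z^{-e}$ modulo $\wp(k((z)))$. A class in the common kernel therefore corresponds to a homomorphism $G\to\Fp$ that is unramified everywhere. These form a space of dimension at most $g$ by the theorem of Hasse and Witt \cite{HW}.
\end{proof}

\section{Eigenvectors}\label{sec:eigen}

The solutions of a system of additive equations form a vector space over $\Fp$, but not over $k$. To diagonalize the action of $G$ on them we must therefore extend scalars formally. We let
$$R=F^{\sep}\otimes_{\Fp}k,$$
and we regard $F^{\sep}$ as a subring of $R$ via $f\mapsto f\otimes 1$. The group $G$ acts on the first factor, and so does the injective ring endomorphism $\varphi(f\otimes c)=f^p\otimes c$. Both commute with multiplication by $1\otimes k$. We extend $\wp$ to $R$ by putting $\wp=\varphi-1$.

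\begin{definition}
By a \emph{character} we mean a homomorphism $\chi\colon G\to k^*$ with open kernel. Its \emph{eigenspace} is the $F$-vector space
$$R_\chi=\{z\in R\colon \sigma(z)=(1\otimes\chi(\sigma))z\text{ for all }\sigma\in G\}.$$
For $i\in\mathbb{Z}$, we let $\pi_i\colon R\to F^{\sep}$ be the ring homomorphism with $\pi_i(f\otimes c)=fc^{p^i}$, and we call the elements $\pi_i(z)$ the \emph{components} of $z$. For a place $P$ we put
$$\mu_P(z)=\inf_{i\in\mathbb{Z}}v_P(\pi_i(z)).$$
\end{definition}

\begin{lemma}\label{lem:comp}
Let $z\in R$. Then we have the following:
\begin{enumerate}
\item[(a)] $\pi_i(\varphi(z))=\pi_{i-1}(z)^p$ for all $i$;
\item[(b)] the components of $z$ lie in a single finite extension of $F$, we have $\mu_P(z)>-\infty$ for all $P$, and $\mu_P(z)\ge 0$ for all but finitely many $P$;
\item[(c)] if $\pi_i(z)=0$ for all sufficiently negative $i$ then $z=0$;
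\item[(d)] if $z\in R_\chi$ then $\sigma(\pi_i(z))=\chi(\sigma)^{p^i}\pi_i(z)$ for all $\sigma\in G$, and so $\pi_i(z)$ is a radical.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=\sum_{r=1}^d f_r\otimes c_r$ with $c_1,\ldots,c_d$ linearly independent over $\Fp$, so that $\pi_i(z)=\sum_r f_rc_r^{p^i}$. Part (a) is immediate from this formula, and (b) holds because every component lies in the $k$-span of $f_1,\ldots,f_d$. When $i$ runs through $d$ consecutive integers, the Moore matrix $(c_r^{p^i})$ is invertible \cite[\S 1.3]{Goss}, which gives (c). Part (d) holds because $\pi_i$ commutes with $G$ and the order of $\chi$ is prime to $p$.
\end{proof}

For $h=\sum_l h_lT^l\in k[T]$ we write $\widehat h=\sum_l t^l\otimes h_l\in R$. Multiplication by $\widehat h$ preserves each $R_\chi$. If $h\ne 0$ then no component of $\widehat h$ vanishes, because $t$ is transcendental over $k$. It then follows from Lemma \ref{lem:comp} (c) that
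\begin{equation}\label{eq:nzd}
h\neq 0\ \text{ and }\ \widehat h z=0\quad\Longrightarrow\quad z=0.
\end{equation}

The next remark is our source of eigenvectors. Note that if the elements of a subgroup $M\subseteq (F^{\sep})^d$ satisfy an additive polynomial equation, then by linearity the elements of $M\otimes_{\Fp}k\subseteq R^d$ satisfy the same equation with the $p$-th power map replaced by $\varphi$.

\begin{remark}\label{rem:eigen}
Let $M$ be a nonzero finite $G$-stable subgroup of $(F^{\sep})^d$ and let $\Gamma$ be the image of $G$ in $\operatorname{Aut}(M)$. If the commutator subgroup of $\Gamma$ is a $p$-group, then $M\otimes_{\Fp}k$ contains a nonzero element of $R_\chi^d$ for some character $\chi$. If $\Gamma$ is abelian and is not a $p$-group, then we can take $\chi\neq 1$.
\end{remark}

\begin{proof}
A finite $p$-group acting on a nonzero vector space in characteristic $p$ has a nonzero fixed vector. Thus $[\Gamma,\Gamma]$ has a nonzero fixed space in $M\otimes k$, and the abelian group $\Gamma/[\Gamma,\Gamma]$ has a common eigenvector in this space. For the second claim, take an element of $\Gamma$ of prime order different from $p$. It has an eigenvalue other than $1$, and the corresponding eigenspace is $\Gamma$-stable and so contains a common eigenvector.
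\end{proof}

We now come to the inequality on which both parts of Theorem \ref{thm:main} depend. It says that, for eigenvectors with no vanishing components, small poles can be ignored in the product formula however many of them there are.

\begin{proposition}\label{prop:key}
Let $\chi$ be a character and let $U$ be a finite subset of $R_\chi$ such that for every $i\in\mathbb{Z}$ there is some $u\in U$ with $\pi_i(u)\neq 0$. Put $\mu_P=\min_{u\in U}\mu_P(u)$. If $\Sigma$ is a finite set of places and
$$\mu_P\ge-\frac{1}{p+2}\qquad\text{for all }P\notin\Sigma,$$
then $\sum_{P\in\Sigma}\mu_P\le 0$.
\end{proposition}

\begin{proof}
Let $a_{P,i}=\min_{u\in U}v_P(\pi_i(u))\in\mathbb{Q}$. For fixed $i$ this is zero for all but finitely many $P$, and applying \eqref{eq:product} to one nonzero $\pi_i(u)$ gives
\begin{equation}\label{eq:sum}
\sum_P a_{P,i}\le 0.
\end{equation}
If $u,u'\in U$ and $\pi_{i-1}(u')\neq 0$, then $\pi_i(u)/\pi_{i-1}(u')^p$ is fixed by $G$ by Lemma \ref{lem:comp} (d), and so it lies in $F$. Hence
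\begin{equation}\label{eq:cong}
a_{P,i}-p\,a_{P,i-1}\in\mathbb{Z}.
\end{equation}

For $P\notin\Sigma$ we put $w_{P,i}=\max(0,-a_{P,i})$, so that $0\le w_{P,i}\le 1/(p+2)$. We claim that
\begin{equation}\label{eq:tele}
a_{P,i}\ge 2(w_{P,i-1}-w_{P,i}).
\end{equation}
Write $w=w_{P,i-1}$. If $w=0$ then the claim follows from $a_{P,i}\ge -w_{P,i}$. If $w>0$ then \eqref{eq:cong} gives $a_{P,i}=l-pw$ for some integer $l$, and $l\ge 0$ since $a_{P,i}>-1$. When $l=0$ we have $w_{P,i}=pw$, and \eqref{eq:tele} reads $-pw\ge 2(1-p)w$, which holds as $p\ge 2$. When $l\ge 1$ we have $a_{P,i}\ge 1-pw\ge 2w$. This proves the claim.

Now let $W_i=\sum_{P\notin\Sigma}w_{P,i}$. Combining \eqref{eq:sum} and \eqref{eq:tele}, we obtain
$$2(W_i-W_{i-1})\ge\sum_{P\in\Sigma}a_{P,i}\ge\sum_{P\in\Sigma}\mu_P$$
for every $i$. The sequence $W_i$ is bounded by Lemma \ref{lem:comp} (b), and so the right-hand side cannot be positive.
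\end{proof}

\section{Proof of Theorem \ref{thm:main} (a)}\label{sec:a}

We let $\widetilde K$ denote the compositum of all finite Galois extensions of $K$ whose Galois group has a $p$-group as its commutator subgroup. This class of groups is closed under subgroups, quotients and finite products, so every finite Galois subextension of $\widetilde K/K$ is of this type. The field $\widetilde K$ contains $K^{\ab}$ and every Galois extension of $K$ of $p$-power degree. We prove the following stronger form of Theorem \ref{thm:main} (a).

\begin{theorem}\label{thm:main2}
With the notation of Notation \ref{not}, for every sufficiently large $N$ the origin is the only $\widetilde K$-point of the curve \eqref{eq:curve}. If $K=k_0(t)$ then this holds with $N=0$. In particular, no field between $K$ and $\widetilde K$ is large.
\end{theorem}

We first rule out solutions that are eigenvectors.

\begin{lemma}\label{lem:curve}
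For every sufficiently large $N$, and for $N=0$ if $F=k(t)$, the following holds. If $\chi$ is a character and $x,y\in R_\chi$ satisfy
$$x=\varphi^2(y)+t\varphi^3(x)+t^2\varphi^4(t^Nx),$$
then $x=y=0$.
\end{lemma}

\begin{proof}
Since $\varphi$ is injective, it is enough to show that $x=0$. Suppose that $x\ne 0$, and write $x_i=\pi_i(x)$ and $y_i=\pi_i(y)$. By Lemma \ref{lem:comp} (a),
$$x_i=y_{i-2}^{p^2}+t\,x_{i-3}^{p^3}+t^2(t^Nx_{i-4})^{p^4},$$
and so \eqref{eq:Hasse} gives
\begin{equation}\label{eq:two}
(t^Nx_{i-4})^{p^4}=D_2x_i,\qquad x_{i-3}^{p^3}=D_1x_i-2tD_2x_i.
\end{equation}
If some $x_i$ vanishes then so do $x_{i-3}$ and $x_{i-4}$. Every integer that is at least $6$ is a sum of threes and fours, so $x_j=0$ for all $j\le i-6$, contradicting Lemma \ref{lem:comp} (c). Hence no component of $x$ vanishes, and we may apply Proposition \ref{prop:key} to $U=\{x\}$.

The numbers $\mu_P=\mu_P(x)$ are finite and the $x_i$ are radicals. Applying Lemma \ref{lem:der} to the two equations in \eqref{eq:two} and taking the infimum over $i$, we find
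\begin{align}
(p^4-1)\mu_P&\ge -Np^4v_P(t)-2d_P,\label{eq:first}\\
(p^3-1)\mu_P&\ge \min(-d_P,\,v_P(t)-2d_P).\label{eq:second}
\end{align}
For $P\notin S$ we have $v_P(t)=0$ and $d_P=1$, and so \eqref{eq:first} gives
\begin{equation}\label{eq:small}
\mu_P\ge-\frac{2}{p^4-1}\ge-\frac1{p+2}.
\end{equation}
Thus $\sum_{P\in S}\mu_P\le 0$ by Proposition \ref{prop:key}. On the other hand, using \eqref{eq:first} at $Q$ and \eqref{eq:second} at the other places of $S$, we get
$$\sum_{P\in S}\mu_P\ge\frac{Np^4-2d_Q}{p^4-1}+\sum_{P\in S\setminus\{Q\}}\frac{\min(-d_P,\,v_P(t)-2d_P)}{p^3-1}.$$
The right-hand side is positive once $N$ exceeds a bound that depends only on $F$ and $t$, and this is a contradiction.

Finally, suppose that $F=k(t)$ and $N=0$. Then \eqref{eq:small} holds for every $P\neq Q$, and Proposition \ref{prop:key} with $\Sigma=\{Q\}$ gives $\mu_Q\le 0$. But the first equation in \eqref{eq:two} and the last assertion of Lemma \ref{lem:der} give $(p^4-1)\mu_Q\ge 2$, which is again a contradiction.
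\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2} and of Theorem \ref{thm:main} (a)]
Take $N$ as in Lemma \ref{lem:curve}, and suppose that \eqref{eq:curve} has a nonzero solution in $\widetilde K\subseteq F^{\sep}$. The equation is additive and has coefficients in $F$, so the $G$-conjugates of this solution generate a nonzero finite $G$-stable group $M\subseteq(F^{\sep})^2$ of solutions. The action of $G$ on $M$ factors through the restriction map $G\to\Gal(\widetilde K/K)$, and hence its image has a $p$-group as its commutator subgroup. Remark \ref{rem:eigen} now produces a nonzero pair $(x,y)\in R_\chi^2$ satisfying the equation in Lemma \ref{lem:curve}, which is impossible.

The polynomial $f(x)=x-tx^{p^3}-t^2(t^Nx)^{p^4}$ has derivative $1$ with respect to $x$. Thus the curve $y^{p^2}=f(x)$ is smooth, and it is geometrically irreducible because $f$ is not a $p$-th power. It has exactly one point over each field between $K$ and $\widetilde K$, and so none of these fields is large.
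\end{proof}

\section{Proof of Theorem \ref{thm:main} (b)}\label{sec:b}

We now study the system $\wp(y_j)=t^jx$. The first step is to show that when there are enough equations, every solution in an eigenspace has $x=0$. We put
$$\rho_P=\max(0,-v_P(t)),\qquad c_P=\frac{2\rho_P+d_P}{p-1},$$
so that $c_P=1/(p-1)$ for $P\notin S$. Two equations already suffice to bound the poles.

\begin{lemma}\label{lem:poles}
Let $\chi$ be a character and let $x,y_0,y_1\in R_\chi$ satisfy $\wp(y_0)=x$ and $\wp(y_1)=tx$. Then we have the following:
\begin{enumerate}
\item[(a)] $\mu_P(y_0)\ge -c_P$ and $\mu_P(y_1)\ge -c_P$ for every place $P$;
\item[(b)] if $\pi_i(y_0)=\pi_i(y_1)=0$ for some $i$, then $x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=y_1-ty_0\in R_\chi$. Eliminating $x$ gives $w=\varphi(y_1)-t\varphi(y_0)$, and so $w_i=\pi_i(w)$ is equal to $\pi_{i-1}(y_1)^p-t\pi_{i-1}(y_0)^p$. Differentiating, we obtain
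\begin{equation}\label{eq:w}
\pi_{i-1}(y_0)^p=-D_1w_i,\qquad \pi_{i-1}(y_1)^p=w_i-tD_1w_i.
\end{equation}
Let $\mu=\min(\mu_P(y_0),\mu_P(y_1))$, which we may assume to be finite. Then $v_P(w_i)\ge\mu-\rho_P$, and Lemma \ref{lem:der} and \eqref{eq:w} give $p\mu\ge\mu-2\rho_P-d_P$. This is (a). Under the hypothesis of (b) we have $w_i=0$, so by \eqref{eq:w} the hypothesis also holds for $i-1$. By induction and Lemma \ref{lem:comp} (c) we get $y_0=0$, and hence $x=0$.
\end{proof}

The poles allowed by Lemma \ref{lem:poles} are too large for Proposition \ref{prop:key}. With more equations we can form linear combinations of the $y_j$ whose poles are smaller. We let
$$s=p^2+p+1,\qquad m=2s-1,$$
and we fix an integer $C>\sum_{P\in S}(c_P+2\rho_P)$.

\begin{lemma}\label{lem:zeros}
Let $\chi$ be a character and let $x,y_0,\ldots,y_m\in R_\chi$ satisfy $\wp(y_j)=t^jx$ for $0\le j\le m$. If $x\neq 0$ then $\mu_Q(y_j)<C$ for some $j$.
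\end{lemma}

\begin{proof}
Let $\nu_P=\min_j\mu_P(y_j)$. Applying Lemma \ref{lem:poles} (a) to the triples $(t^jx,y_j,y_{j+1})$ shows that $\nu_P\ge-c_P$ for all $P$.

For a polynomial $a=\sum_j a_jT^j\in F[T]$ of degree at most $m$, we put $Y(a)=\sum_j a_jy_j\in R_\chi$ and $a^{(l)}=\sum_j a_j^{p^l}T^j$. The equations give
\begin{equation}\label{eq:twist}
\varphi(Y(a))=Y(a^{(1)})+a^{(1)}(t)\,x.
\end{equation}
Let
$$A=(T^p-t)(T^{p^2}-t),\qquad u_r=Y(T^rA)\quad(0\le r\le s),$$
noting that $\deg A=s-1$. Both $A^{(1)}$ and $A^{(2)}$ vanish at $T=t$, so two applications of \eqref{eq:twist} give $\varphi^2(u_r)=Y(T^rA^{(2)})$. The coefficients of $A^{(2)}$ lie in $\Fp[t]$, and so for $P\notin S$ we have
$$\mu_P(u_r)\ge\frac{\nu_P}{p^2}\ge-\frac{1}{p^2(p-1)}\ge-\frac1{p+2}.$$
The coefficients of $A$ have degree at most two in $t$, and so for $P\in S$ we have $\mu_P(u_r)\ge\nu_P-2\rho_P$.

We claim that for each $i$ some $\pi_i(u_r)$ is nonzero. Suppose that they all vanish for some $i$, and for $\deg a\le m$ define
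$$Z(a)=\sum_j a_j\,\pi_{i-1}(y_j)^p=\pi_i(Y(a))+a(t)\pi_i(x).$$
The map $Z$ is $F$-linear, and the first expression shows that $D_1(Z(a))=Z(\partial a)$, where $\partial a=\sum_j(D_1a_j)T^j$. Let $B=(T-t)A$, which is monic of degree $s$. For $0\le r<s$ the second expression gives $Z(T^rB)=\pi_i(u_{r+1}-tu_r)=0$, and hence also $Z(T^r\partial B)=0$. Now $B$ is the product of $B_l=T^{p^l}-t$ for $l=0,1,2$. These three polynomials are pairwise coprime and $\partial B=-(B_0B_1+B_0B_2+B_1B_2)$, so $B$ and $\partial B$ are coprime. Each of $1$ and $T$ can therefore be written as $\alpha B+\beta\,\partial B$ with $\alpha,\beta\in F[T]$ of degree less than $s$. It follows that $Z(1)=Z(T)=0$; that is, $\pi_{i-1}(y_0)=\pi_{i-1}(y_1)=0$. By Lemma \ref{lem:poles} (b) this forces $x=0$, which proves the claim.

Proposition \ref{prop:key} now applies to $U=\{u_0,\ldots,u_s\}$ and $\Sigma=S$, and it gives $\sum_{P\in S}(\nu_P-2\rho_P)\le 0$. Since $\nu_P\ge -c_P$ for $P\neq Q$, we conclude that $\nu_Q<C$.
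\end{proof}

We put $n_0=2m+1+C+\lceil pc_Q\rceil$, which depends only on $F$ and $t$.

\begin{proposition}\label{prop:vanish}
Let $\chi$ be a character and let $x,y_0,\ldots,y_{n_0}\in R_\chi$ satisfy $\wp(y_j)=t^jx$ for $0\le j\le n_0$. Then $x=0$. In particular, if $x\in F$ and $t^jx\in\wp(F)$ for $0\le j\le n_0$, then $x=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:poles} (a) we have $\mu_Q(y_{n_0})\ge-c_Q$, and so $\mu_Q(t^{n_0}x)\ge-pc_Q$. Since $t$ has a pole at $Q$, it follows that $\mu_Q(t^jx)\ge C$ for $0\le j\le 2m+1$.

Fix such a $j$ and write $\eta_i=\pi_i(y_j)$. Then
$$v_Q(\eta_i-\eta_{i-1}^p)\ge C>0\qquad\text{for all }i.$$
If $v_Q(\eta_i)<0$ for some $i$ then $v_Q(\eta_{i+l})=p^lv_Q(\eta_i)$ for all $l\ge 0$, contrary to Lemma \ref{lem:comp} (b). Thus each $\eta_i$ has a residue in $k$, and these residues are of the form $\gamma_j^{p^i}$ for a single $\gamma_j\in k$. The elements $\zeta_i=\eta_i-\gamma_j^{p^i}$ have positive valuation and satisfy $v_Q(\zeta_i)\ge\min(C,pv_Q(\zeta_{i-1}))$. They lie in one finite extension of $F$, so there is some $\epsilon>0$ with $v_Q(\zeta_i)\ge\epsilon$ for all $i$. Iterating, we get $v_Q(\zeta_i)\ge\min(C,p^l\epsilon)$ for every $l\ge 0$. We have shown that
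\begin{equation}\label{eq:close}
\mu_Q(y_j-1\otimes\gamma_j)\ge C\qquad(0\le j\le 2m+1).
\end{equation}

By linear algebra there is a nonzero polynomial $h=\sum_{l=0}^{m+1}h_lT^l\in k[T]$ with $\sum_l h_l\gamma_{j+l}=0$ for $0\le j\le m$. For these $j$ we let
$$z_j=\sum_l(1\otimes h_l)\,y_{j+l}=\sum_l(1\otimes h_l)(y_{j+l}-1\otimes\gamma_{j+l}).$$
The first expression shows that $z_j\in R_\chi$ and $\wp(z_j)=t^j\widehat hx$. The second, together with \eqref{eq:close}, shows that $\mu_Q(z_j)\ge C$. Hence $\widehat hx=0$ by Lemma \ref{lem:zeros}, and $x=0$ by \eqref{eq:nzd}. The last assertion follows by taking $\chi=1$.
\end{proof}

Proposition \ref{prop:vanish} will take care of the prime-to-$p$ part of an abelian Galois group. For the $p$-part we need one more lemma. For each place $P$, let $t_P=t$ if $t$ is regular at $P$ and let $t_P=1/t$ otherwise. The differential $dt_P$ is nonzero and regular at $P$, and it vanishes at $P$ for only finitely many $P$. We fix an integer $\delta$ with $v_P(dt_P)<\delta$ for all $P$, and we put
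$$n=n_0+\max\bigl(g(n_0+1),\,(2\delta+1)^2\bigr).$$
This is the integer that appears in Theorem \ref{thm:main} (b).

\begin{lemma}\label{lem:functional}
Let $b_1,\ldots,b_d\in F^*$, with $d\ge 1$. Then there are an $\Fp$-linear map $\lambda\colon F\to k$ that vanishes on $\wp(F)$ and a nonzero polynomial $h=\sum_l h_lT^l\in k[T]$ of degree at most $n-n_0$ such that:
\begin{enumerate}
\item[(i)] $\lambda(t^jb_r)\neq 0$ for some $r$ and some $j$ with $0\le j\le n$;
\item[(ii)] $\sum_l h_l\,\lambda(t^{j+l}b_r)=0$ for all $r$ and all $j$ with $0\le j\le n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\{t^jb_r\colon 0\le j\le n,\ 1\le r\le d\}$. We first show that one of the maps $\lambda_{P,e}$ in \eqref{eq:lambda} does not vanish on $X$. If they all do, then by Remark \ref{rem:unram} the classes $[t^jb_1]$ with $0\le j\le n$ lie in a subspace of $H$ of dimension at most $g$. For $a\in\Fp[T]$ of degree at most $g(n_0+1)$, the requirement that $[t^ja(t)b_1]=0$ for $0\le j\le n_0$ then amounts to at most $g(n_0+1)$ linear conditions. It is therefore met by some $a\neq 0$, which contradicts Proposition \ref{prop:vanish}.

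Fix a place $P$ for which some $\lambda_{P,e}$ does not vanish on $X$. Let $b_r^*=b_r$ if $t_P=t$, and let $b_r^*=t^nb_r$ otherwise. Then $X$ consists of the elements $t_P^jb_r^*$ with $0\le j\le n$, and so $E=\max_r(-v_P(b_r^*))$ is the largest order of a pole at $P$ of an element of $X$.

We claim that $e$ can be chosen so that $\lambda_{P,e}$ does not vanish on $X$ and $e\ge E-2\delta$. This is clear if $E\le 2\delta$, so suppose that $E>2\delta$ and take $b=b_r^*$ with $v_P(b)=-E$. The identity $b\,dt_P=d(t_Pb)-t_P\,db$ shows that $v_P(df)\le -E+\delta-1$ for some $f\in\{b,t_Pb\}\subseteq X$. Hence $\kappa_e(f)\ne 0$ for some $e\ge E-\delta$ prime to $p$. As $pe\ge 2(E-\delta)>E$, we have $\lambda_{P,e}(f)=\kappa_e(f)\neq 0$, which proves the claim.

Let $\lambda=\lambda_{P,e}$ for such an $e$, so that (i) holds. On $X$, the only terms of \eqref{eq:lambda} that can be nonzero are those indexed by $I=\{i\ge 0\colon ep^i\le E\}$. For $i\in I$ we have $E-2\delta\le ep^i\le E$. Thus $|I|\le 2\delta+1$, and the $k$-linear map $\kappa_{ep^i}$ kills every $f$ with $v_P(f)\ge-E+2\delta+1$.

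If $t_P=1/t$ and $0\le j\le n_0$, then $t^jb_r=t_P^{n-j}b_r^*$ has valuation at least $-E+2\delta+1$, and so (ii) holds with $h=1$. If $t_P=t$ and $i\in I$, then $\kappa_{ep^i}$ kills $(t-t(P))^{2\delta+1}t^jb_r$ for all $j\ge 0$. In other words, the sequence $j\mapsto\kappa_{ep^i}(t^jb_r)$ satisfies the linear recurrence with characteristic polynomial $(T-t(P))^{2\delta+1}$. Its termwise $p^i$-th root satisfies the recurrence with characteristic polynomial $(T-t(P)^{1/p^i})^{2\delta+1}$. Hence (ii) holds with
$$h=\prod_{i\in I}\bigl(T-t(P)^{1/p^i}\bigr)^{2\delta+1},$$
which has degree at most $(2\delta+1)^2$.
\end{proof}

We can now prove Theorem \ref{thm:main} (b) for the field $F$.

\begin{proposition}\label{prop:F}
Let $x,y_0,\ldots,y_n\in F^{\ab}$ satisfy $y_j^p-y_j=t^jx$ for $0\le j\le n$. Then $x\in F$.
\end{proposition}

\begin{proof}
The $G$-conjugates of $(x,y_0,\ldots,y_n)$ generate a finite group $M\subseteq(F^{\ab})^{n+2}$ of solutions of the system, and the image $\Gamma$ of $G$ in $\operatorname{Aut}(M)$ is abelian.

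We first show that $\Gamma$ is a $p$-group. If it is not, then Remark \ref{rem:eigen} gives a nonzero solution $(x',y_0',\ldots,y_n')$ with entries in $R_\chi$ for some $\chi\neq 1$. By Proposition \ref{prop:vanish} we have $x'=0$. Each $y_j'$ then lies in the kernel of $\wp$ on $R$, which is $\Fp\otimes k$, and so it is fixed by $G$. Since $\chi\ne 1$, this forces $y_j'=0$ for all $j$, a contradiction.

Let $V\subseteq F^{\ab}$ be the projection of $M$ to the first coordinate, and suppose that $x\notin F$. Then the $p$-group $\Gamma$ has a nonzero fixed vector in $V/(V\cap F)$. After replacing our solution by another element of $M$, we may therefore assume that $x\notin F$ and that
$$b(\sigma):=\sigma(x)-x\in F\qquad\text{for all }\sigma\in G.$$
Then $b\colon G\to F$ is a nonzero homomorphism with open kernel. Let $b_1,\ldots,b_d$ be an $\Fp$-basis of its image. By \S\ref{sec:AS} there are $f_1,\ldots,f_d\in F$, whose classes in $H$ are linearly independent, such that
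$$b(\sigma)=\sum_{r=1}^d\langle f_r,\sigma\rangle\, b_r.$$

For $0\le j\le n$ we have $\wp(\sigma(y_j)-y_j)=t^jb(\sigma)$, and so for all $\sigma,\tau\in G$,
$$\sum_r\langle f_r,\sigma\rangle\langle t^jb_r,\tau\rangle=\langle t^jb(\sigma),\tau\rangle=(\tau-1)(\sigma-1)y_j.$$
Because $y_j\in F^{\ab}$, the right-hand side is symmetric in $\sigma$ and $\tau$. The pairing embeds $H\otimes_{\Fp}H$ in the space of functions on $G\times G$, and so this symmetry says that
\begin{equation}\label{eq:sym}
\sum_r[t^jb_r]\otimes[f_r]=\sum_r[f_r]\otimes[t^jb_r]\qquad(0\le j\le n).
\end{equation}

Take $\lambda$ and $h$ as in Lemma \ref{lem:functional}, and let $\beta=\sum_r b_r\otimes\lambda(f_r)$. This is an element of $F\otimes_{\Fp}k$, which is contained in the eigenspace of the trivial character. Applying $1\otimes\lambda$ to \eqref{eq:sym}, we see that the class of $t^j\beta$ in $H\otimes k=(F\otimes k)/\wp(F\otimes k)$ is
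\begin{equation}\label{eq:class}
[t^j\beta]=\sum_r[f_r]\otimes\lambda(t^jb_r)\qquad(0\le j\le n).
\end{equation}
By property (ii), it follows that $t^j\widehat h\beta\in\wp(F\otimes k)$ for $0\le j\le n_0$. Proposition \ref{prop:vanish} gives $\widehat h\beta=0$, and so $\beta=0$ by \eqref{eq:nzd}. Since the $[f_r]$ are linearly independent, \eqref{eq:class} now shows that $\lambda(t^jb_r)=0$ for all $r$ and $0\le j\le n$. This contradicts property (i), and so $x\in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (b)]
If $x\in K$ then each equation $Y^p-Y=t^jx$ has a solution in a cyclic extension of $K$, and hence in $K^{\ab}$.

Conversely, suppose that $x,y_0,\ldots,y_n\in K^{\ab}$ satisfy $y_j^p-y_j=t^jx$. Since $K^{\ab}\subseteq F^{\ab}$, Proposition \ref{prop:F} shows that $x\in F$. Hence $(\tau-1)y_j\in\Fp$ for every $\tau\in G$. Let $\sigma\in\Gal(K^{\ab}/K)$. The restriction of $\tau$ to $K^{\ab}$ commutes with $\sigma$, and so
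$$(\tau-1)(\sigma-1)y_j=(\sigma-1)(\tau-1)y_j=0.$$
Thus $\sigma(y_j)-y_j\in F$. As $t\in K$, we get $t^j(\sigma(x)-x)=\wp(\sigma(y_j)-y_j)\in\wp(F)$ for $0\le j\le n$, and the last assertion of Proposition \ref{prop:vanish} gives $\sigma(x)=x$. This holds for every $\sigma$, and so $x\in K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H10}]
An infinite finitely generated field of characteristic $p$ is a function field over $\Fp$, so Theorem \ref{thm:main} (b) applies. Given a system over $K$ in variables $x_1,\ldots,x_d$, we adjoin new variables $y_{r,j}$ and the equations $y_{r,j}^p-y_{r,j}=t^jx_r$ for $1\le r\le d$ and $0\le j\le n$. The enlarged system has a solution in $K^{\ab}$ if and only if the original system has a solution in $K$. The corollary now follows from Theorem \ref{thm:ES}.
\end{proof}

\begin{remark}
For any field $k_0$ of positive characteristic, the same argument reduces the existential theory of $k_0(t)$ to that of $k_0(t)^{\ab}$, in the language of rings with a constant for $t$. A recent preprint of Fehm \cite{Fehm2} shows that the former is always undecidable. Granting this, so is the latter, for instance when $k_0=\bar{\mathbb{F}}_p$.
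\end{remark}

\begin{thebibliography}{99}

\bibitem{BF} L. Bary-Soroker and A. Fehm, Open problems in the theory of ample fields. In \emph{Geometric and differential Galois theories}, S\'emin. Congr. 27, Soc. Math. France, Paris, 2013, 1--11.

\bibitem{ES} K. Eisentr\"ager and A. Shlapentokh, Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field. \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 2103--2138.

\bibitem{Fehm1} A. Fehm, Subfields of ample fields. Rational maps and definability. \emph{J. Algebra} \textbf{323} (2010), 1738--1744.

\bibitem{Fehm2} A. Fehm, Existential definability in $\mathbb{F}_p(t)$. Preprint, 2026, arXiv:2612.11560.

\bibitem{FP} A. Fehm and S. Petersen, On the rank of abelian varieties over ample fields. \emph{Int. J. Number Theory} \textbf{6} (2010), 579--586.

\bibitem{FJ} M. D. Fried and M. Jarden, \emph{Field arithmetic}. Third edition, Springer, Berlin, 2008.

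\bibitem{Goss} D. Goss, \emph{Basic structures of function field arithmetic}. Springer, Berlin, 1996.

\bibitem{HW} H. Hasse and E. Witt, Zyklische unverzweigte Erweiterungsk\"orper vom Primzahlgrade $p$ \"uber einem algebraischen Funktionenk\"orper der Charakteristik $p$. \emph{Monatsh. Math. Phys.} \textbf{43} (1936), 477--492.

\bibitem{Jarden} M. Jarden, \emph{Algebraic patching}. Springer, Heidelberg, 2011.

\bibitem{Je} S. Jeong, Rational points on algebraic curves that change genus. \emph{J. Number Theory} \textbf{67} (1997), 170--181.

\bibitem{Koe} J. Koenigsmann, Undecidability in number theory. In \emph{Model theory in algebra, analysis and arithmetic}, Lecture Notes in Math. 2111, Springer, Heidelberg, 2014, 159--195.

\bibitem{MSU} C. Mart\'inez-Ranero, D. Salcedo and J. Utreras, Undecidability of infinite algebraic extensions of $\mathbb{F}_p(t)$. Preprint, 2024.

\bibitem{MR} B. Mazur and K. Rubin, Diophantine stability. With an appendix by M. Larsen. \emph{Amer. J. Math.} \textbf{140} (2018), 571--616.

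\bibitem{Oe} J. Oesterl\'e, Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$. \emph{Invent. Math.} \textbf{78} (1984), 13--88.

\bibitem{Ph} T. Pheidas, Hilbert's tenth problem for fields of rational functions over finite fields. \emph{Invent. Math.} \textbf{103} (1991), 1--8.

\bibitem{Pop1} F. Pop, Embedding problems over large fields. \emph{Ann. of Math. (2)} \textbf{144} (1996), 1--34.

\bibitem{Pop2} F. Pop, Little survey on large fields---old \& new. In \emph{Valuation theory in interaction}, Eur. Math. Soc., Z\"urich, 2014, 432--463.

\bibitem{Ro} M. Rosenlicht, Some rationality questions on algebraic groups. \emph{Ann. Mat. Pura Appl. (4)} \textbf{43} (1957), 25--50.

\bibitem{Ru} P. Russell, Forms of the affine line and its additive group. \emph{Pacific J. Math.} \textbf{32} (1970), 527--539.

\bibitem{SS} A. Shlapentokh and C. Springer, First-order definitions of rings of integral functions over algebraic extensions of function fields and undecidability. Preprint, 2024.

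\bibitem{Vi} C. R. Videla, Hilbert's tenth problem for rational function fields in characteristic $2$. \emph{Proc. Amer. Math. Soc.} \textbf{120} (1994), 249--253.

\bibitem{Vo} J. F. Voloch, A Diophantine problem on algebraic curves over function fields of positive characteristic. \emph{Bull. Soc. Math. France} \textbf{119} (1991), 121--126.

\end{thebibliography}

\end{document}
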